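# Minimal generic hugeness is inconsistent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that there is no normal, $\kappa$-complete, $\kappa^+$-saturated ideal on $[\kappa^+]^\kappa$. More generally, no successor cardinal $\kappa$ is generically huge by $\kappa^+$-c.c. forcing. In particular, each of Foreman's minimal generic hugeness axioms is inconsistent. Previously, such hypotheses were known only to conflict with other generic large cardinal axioms. We also obtain stronger restrictions on ideals on $[\lambda]^\kappa$ for $\lambda>\kappa^+$.

## 1. Introduction

Write $[\lambda]^\kappa=\{z\subseteq\lambda:\operatorname{ot}(z)=\kappa\}$. Ideals are proper, ideals on a cardinal contain all singletons, and "normal" includes "fine". A *generic embedding* is an elementary embedding $j:V\to M$, with $M$ transitive, that is definable in a set-generic extension $V[G]$.

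A cardinal $\kappa$ is *$\mathbb P$-generically $n$-huge* if $\mathbb P$ forces that there is a generic embedding with critical point $\kappa$ such that $M$ is closed under $j^n(\kappa)$-sequences from $V[G]$. We omit $n$ when $n=1$. A cardinal $\kappa=\mu^+$ is *minimally generically $n$-huge* if it is $\operatorname{Col}(\mu,\kappa)$-generically $n$-huge. These principles are among the generic large cardinal axioms proposed by Foreman [6]. We use the formulation in [5].

### Previous results

Woodin showed that, under CH, an $\omega_1$-dense ideal on $\omega_1$ cannot coexist with a normal ideal on $[\omega_2]^{\omega_1}$ whose quotient is $\operatorname{Col}(\omega,{<}\omega_2)$. Eskew strengthened this as follows.

**Theorem (Eskew [3]).** *Suppose that the successor cardinal $\kappa$ carries a $\kappa$-complete, $\kappa$-dense ideal, and let $\lambda>\kappa$.*

1. *If $\lambda$ is weakly inaccessible, there is no normal, $\kappa$-complete, $\lambda^+$-saturated ideal on $[\lambda]^\kappa$.*
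2. *If $\lambda$ is a successor cardinal, there is no normal, $\kappa$-complete, $\lambda$-saturated ideal on $[\lambda]^\kappa$ whose quotient has uniform density $\lambda$ and preserves $\lambda^+$-saturated ideals on $\lambda$.*

Woodin also showed that $\omega_1$ cannot be minimally generically 3-huge while $\omega_3$ is minimally generically huge. Eskew improved this in [4] and again in [5], where he proved that $\kappa$ and $\kappa^+$ cannot both be minimally generically huge.

Each of these results concerns a pair of hypotheses. The existence of a normal, $\kappa$-complete, $\kappa^+$-saturated ideal on $[\kappa^+]^\kappa$ is left open in [3]. Two related problems are stated in [5, §3]: whether any successor cardinal can be minimally generically huge, and whether $\omega_1$ can be generically huge by $\omega_2$-c.c. forcing.

### New results

We answer all three questions negatively, with no assumption on cardinal arithmetic.

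**Theorem A.** *Let $\lambda=\kappa^+$, and let $G$ be generic for a $\lambda$-c.c. forcing. There is no generic embedding $j:V\to M\subseteq V[G]$ with critical point $\kappa$ such that $j(\kappa)=\lambda$ and $M$ is closed under $\lambda$-sequences from $V[G]$.*

**Corollary.**

1. *There is no normal, $\kappa$-complete, $\kappa^+$-saturated ideal on $[\kappa^+]^\kappa$.*
2. *No successor cardinal $\kappa$ is $\mathbb P$-generically huge for a $\kappa^+$-c.c. poset $\mathbb P$.*
3. *No successor cardinal is minimally generically $n$-huge, for any $n\ge1$.*

Thus for $\lambda=\kappa^+$, which includes Woodin's original case, part (2) of Eskew's theorem holds without the dense ideal and without either hypothesis on the quotient.

Three natural weakenings of the refuted statement are consistent relative to large cardinals:

- One may require closure only under sequences of length ${<}j(\kappa)$ (Kunen [8]).
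- One may take $\kappa=\omega_1$ and $\lambda=\omega_3$ (Magidor [9]; see also [3]).
- For $\kappa=\omega_2$, one may replace "$\kappa^+$-saturated" by "$\kappa^+$-presaturated" (Cox and Eskew [1]).

Two shorter arguments treat larger $\lambda$. The first replaces "dense" by "saturated" in part (1) of Eskew's theorem.

**Theorem B.** *Suppose that the successor cardinal $\kappa$ carries a $\kappa$-complete, $\kappa^+$-saturated ideal. Then for no limit cardinal $\lambda>\kappa$ is there a normal, $\kappa$-complete, $\lambda^+$-saturated ideal on $[\lambda]^\kappa$.*

The second restricts the quotient in part (2) when the preservation hypothesis is dropped.

**Theorem C.** *Suppose that the successor cardinal $\kappa$ carries a $\kappa$-complete, $\kappa$-dense ideal. Let $\lambda>\kappa$, and let $J$ be a normal, $\kappa$-complete, $\lambda$-saturated ideal on $[\lambda]^\kappa$ whose quotient $\mathbb B$ has density at most $\lambda$. If $G\subseteq\mathbb B$ is generic, then there are a poset $Q\in V$ of size ${<}\lambda$ and a $V$-generic $g\subseteq Q$ in $V[G]$ such that $V[g]$ and $V[G]$ have the same sequences of ordinals of length ${<}\lambda$.*

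For successor $\lambda>\kappa^+$, we do not decide whether the ideals in Theorem C can coexist.

### Method

We study functions on a regular cardinal that are invariant under composition with canonical functions. Section 3 shows that an embedding as in Theorem A makes every invariant function on $\lambda$ almost constant on the ordinals of cofinality $\kappa$. By the chain condition, no invariant set in $V[G]$ splits this set of ordinals. Section 4 reflects this fact to obtain a set $T\subseteq\kappa$ that no invariant set splits, and then exhibits an invariant set that splits $j(T)$.

Several ingredients have precedents. Cox and Eskew [2] and Eskew [5] define objects inside $M$ from well-orders that are approximated by ground model sets. The counting in Step 1 of Section 3 is in the style of Jech and Prikry [7]. The claim in Lemma 4.2 adapts Shelah's argument that a regular cardinal $\theta$ whose successor is preserved must satisfy $\operatorname{cf}\theta=\operatorname{cf}|\theta|$ in the extension [10, Ch. XIII].

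## 2. Preliminaries

We use the following standard facts. For the first, see [6, §2].

**Fact 2.1.** Let $J$ be a normal $\lambda^+$-saturated ideal on $Z\subseteq\mathcal P(\lambda)$, and let $G\subseteq\mathcal P(Z)/J$ be generic. The ultrapower gives a generic embedding $j:V\to M$ such that $M$ is closed under $\lambda$-sequences from $V[G]$ and $[\mathrm{id}]=j[\lambda]$.

- If $Z=[\lambda]^\kappa$ with $\kappa<\lambda$, and $J$ is $\kappa$-complete, then $\operatorname{crit}(j)=\kappa$ and $j(\kappa)=\lambda$.
- If $Z=\lambda$ is a successor cardinal, then $\operatorname{crit}(j)=\lambda$ and $j(\lambda)=(\lambda^+)^V$.

If $\kappa$ carries a $\kappa$-complete ideal that is $\kappa^+$-saturated, or $\kappa$-dense, then it carries a normal ideal with the same property (Solovay; see [3, §2]).

**Fact 2.2.** Let $\lambda$ be regular and uncountable. A $\lambda$-c.c. forcing preserves cofinalities $\ge\lambda$. Every subset of $V$ of size ${<}\lambda$ in the extension is covered by a set in $V$ of size ${<}\lambda$. If $\theta\ge\lambda$ is regular and $p$ forces that $\dot C$ is club in $\theta$, then $p\Vdash C\subseteq\dot C$ for some club $C\in V$. In particular, stationary subsets of $\theta$ are preserved.

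### Canonical functions

Let $\theta$ be regular and uncountable. A *filtration* of $\alpha<\theta^+$ is a continuous $\subseteq$-increasing sequence $\vec a=\langle a_\xi:\xi<\theta\rangle$ of sets of size ${<}\theta$ with union $\alpha$. The associated *canonical function* is $f_\alpha(\xi)=\operatorname{ot}(a_\xi)$. The value of $\theta$ will be clear from context.

**(C1)** Any two filtrations of $\alpha$ agree on a club. Every subset of $\alpha$ of size ${<}\theta$ is contained in some $a_\xi$. If $\beta<\alpha$, then $\langle a_\xi\cap\beta:\xi<\theta\rangle$ is a filtration of $\beta$.

**(C2)** Let $\alpha$ be a limit ordinal. If $\operatorname{cf}\alpha<\theta$, then $\operatorname{cf}f_\alpha(\xi)=\operatorname{cf}\alpha$ for all large $\xi$. If $\operatorname{cf}\alpha=\theta$, then $\operatorname{cf}f_\alpha(\xi)=\operatorname{cf}\xi$ for club many $\xi$.

Indeed, in the first case $a_\xi$ is eventually cofinal in $\alpha$. In the second case, club many limit ordinals $\xi$ satisfy $\sup a_\eta<\sup a_\xi$ for all $\eta<\xi$.

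**(C3)** If a generic embedding $j$ has critical point $\theta$, then $j(f_\alpha)(\theta)=\alpha$, because $j(\vec a)_\theta=j[\alpha]$.

**Definition 2.3.** A function $F$ with domain $\theta$ is *invariant* if, for every $\alpha<\theta^+$ of cofinality $\theta$,
$$F(f_\alpha(\xi))=F(\xi)\quad\text{for club many }\xi<\theta.$$
A subset of $\theta$ is invariant if its characteristic function is. A set $S$ *splits* $T$ if both $T\cap S$ and $T\setminus S$ are stationary.

By (C1), invariance does not depend on the choice of filtrations. By (C2), the set $S^\theta_\nu=\{\xi<\theta:\operatorname{cf}\xi=\nu\}$ is invariant for every regular $\nu<\theta$.

## 3. Invariant functions on $\kappa^+$

In this section we assume the following.

> $(\dagger)$ $\lambda=\kappa^+$, and $j:V\to M\subseteq V[G]$ is a generic embedding with critical point $\kappa$ and $j(\kappa)=\lambda$. The model $M$ is closed under $\lambda$-sequences from $V[G]$, and $(\lambda^+)^V$ is a cardinal in $V[G]$.

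As a critical point, $\kappa$ is regular and uncountable in $V$. So $\lambda$ is regular in $M$, and by closure also in $V[G]$. The three models have the same $\lambda^+$, which equals $j(\lambda)$. They agree about which ordinals below $\lambda^+$ have cofinality $\lambda$. Moreover, $H_{\lambda^+}^M=H_{\lambda^+}^{V[G]}$, and filtrations of length $\lambda$ from $V$ remain filtrations in $M$ and in $V[G]$.

**Proposition 3.1.** *Assume $(\dagger)$. In $V$, every invariant function $F$ on $\lambda$ is constant on $D\cap S^\lambda_\kappa$ for some club $D\subseteq\lambda$.*

*Proof.* For $\alpha<\lambda^+$ put
$$Y_\alpha=\bigcup\{j(a):a\in V,\ a\subseteq\alpha,\ |a|^V<\lambda\},\qquad \ell(\alpha)=\operatorname{ot}(Y_\alpha).$$
Let $\delta=\sup j[\lambda]$. Then $\delta<\lambda^+=j(\lambda)$, and $\delta\in j(C)$ for every club $C\subseteq\lambda$ in $V$. If $\vec a\in V$ is a filtration of $\alpha$ with canonical function $f_\alpha$, then
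$$Y_\alpha=\bigcup_{\xi<\lambda}j(a_\xi)=j(\vec a)_\delta,\qquad\text{so}\qquad \ell(\alpha)=j(f_\alpha)(\delta)<\lambda^+. \tag{1}$$

The main point is that the whole function $\ell$, whose domain is $\lambda^+$, belongs to $M$. We prove this in Steps 1 and 2.

**Step 1: a small family of bounded sets.** In $V$, fix a transitive $N\prec H_\lambda$ with $\lambda\subseteq N$ and $|N|=\lambda$. Write $N$ as an increasing union $\bigcup_{\beta<\lambda}N_\beta$ of sets of size at most $\kappa$. Then $j(N)$ is a transitive elementary submodel of $H^M_{\lambda^+}$, and $\lambda^+\subseteq j(N)$. Let
$$\mathcal X=\{t\in V\cap j(N):t\text{ is a bounded subset of }\lambda\}.$$
We claim that $|\mathcal X|\le\lambda$ in $V[G]$.

First let $t\in\mathcal X$ be a subset of $\kappa$. For each $\xi<\kappa$ we have $j(t\cap\xi)=t\cap\xi\in j(N)$, and hence $t\cap\xi\in N$. So there is $\beta<\lambda$ such that $t\cap\xi\in N_\beta$ for all $\xi<\kappa$. Applying $j$ to this statement gives
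$$t=j(t)\cap\kappa\in j(N_\beta).$$
Each $j(N_\beta)$ has size at most $j(\kappa)=\lambda$ in $M$. Therefore $\mathcal X$ contains at most $\lambda$ subsets of $\kappa$.

Now let $\kappa\le\zeta<\lambda$, and choose a well-order $w\in N$ of $\kappa$ of type $\zeta$. Then $w=j(w)\cap(\kappa\times\kappa)\in j(N)$. So the isomorphism $\pi:(\kappa,w)\to\zeta$ lies in $V\cap j(N)$. The map $t\mapsto\pi^{-1}[t]$ injects $\mathcal X\cap\mathcal P(\zeta)$ into $\mathcal X\cap\mathcal P(\kappa)$. This proves the claim.

Since $\mathcal X\subseteq M$, the closure of $M$ gives $j\restriction\mathcal X\in M$. Note also that $\lambda\subseteq\mathcal X$.

**Step 2: $\ell\in M$.** For a filtration $\vec a$ of $\alpha<\lambda^+$ and $\xi<\eta<\lambda$, let
$$t_{\xi\eta}=\{\operatorname{ot}(a_\eta\cap\nu):\nu\in a_\xi\}.$$
Let $e_{\xi\eta}:\operatorname{ot}(a_\xi)\to\operatorname{ot}(a_\eta)$ be the increasing enumeration of $t_{\xi\eta}$. This is the map induced on order types by the inclusion $a_\xi\subseteq a_\eta$. Call a pair $(\vec a,C)\in M$ *good for $\alpha$* if $\vec a$ is a filtration of $\alpha$, $C\subseteq\lambda$ is club, and $t_{\xi\eta}\in\mathcal X$ for all $\xi<\eta$ in $C$.

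Every $\alpha<\lambda^+$ has a good pair. Indeed, $\alpha$ has one filtration in $V$ and another in $j(N)$. These agree on a club $C\in M$. For $\xi<\eta$ in $C$, the set $t_{\xi\eta}$ can then be computed both in $V$ and in $j(N)$.

Let $(\vec a,C)$ be any good pair for $\alpha$. For $\xi<\eta$ in $C$, the map $e_{\xi\eta}$ is in $V$, and $j(e_{\xi\eta})$ is the increasing enumeration of $j(t_{\xi\eta})$. Thus
$$\big\langle j(\operatorname{ot}(a_\xi)),\ j(e_{\xi\eta}):\xi<\eta\text{ in }C\big\rangle \tag{2}$$
is a directed system of linear orders, and $M$ can compute it from $(\vec a,C)$ and $j\restriction\mathcal X$.

The direct limit of (2) has order type $\ell(\alpha)$. To see this, shrink $C$ to a club on which $\vec a$ agrees with a filtration $\vec b\in V$. Shrinking does not change the limit. By elementarity, the system is now isomorphic to the system of sets $j(b_\xi)$, for $\xi\in C$, with the inclusion maps. By (1), their union is $Y_\alpha$.

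Hence $M$ can define $\ell(\alpha)$, uniformly in $\alpha$, as the order type of the limit of (2) for any good pair. So $\ell\in M$.

**Step 3: conclusion.** The set
$$E=\{\alpha<\lambda^+:\ell[\alpha]\subseteq\alpha\}$$
is club in $\lambda^+$, and it belongs to $M$ by Step 2.

Let $\alpha\in E$ have cofinality $\lambda$. Then $Y_\alpha=\bigcup_{\beta<\alpha}Y_\beta$, and each $Y_\beta=Y_\alpha\cap j(\beta)$ is an initial segment of $Y_\alpha$. So $\ell(\alpha)=\sup_{\beta<\alpha}\ell(\beta)\le\alpha$. Since $j[\alpha]\subseteq Y_\alpha$, we get $\ell(\alpha)=\alpha$.

By invariance, $F\circ f_\alpha$ and $F$ agree on a club $C\in V$. Since $\delta\in j(C)$, equation (1) gives
$$j(F)(\alpha)=j(F)\big(j(f_\alpha)(\delta)\big)=j(F)(\delta).$$
Thus $M$ satisfies that $j(F)$ is constant on the points of cofinality $j(\kappa)$ in some club subset of $j(\lambda)$. The proposition follows by elementarity. ∎

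## 4. Proof of Theorem A

Suppose that $j:V\to M\subseteq V[G]$ is a counterexample to Theorem A. We may assume that $G$ is generic for a $\lambda$-c.c. complete Boolean algebra. The chain condition implies $(\dagger)$. Put
$$T_0=(S^\lambda_\kappa)^V.$$

For a filtration $\vec a$ and a set $x$ of pairs of ordinals, let
$$R(\vec a,x)=\{\alpha:\exists\xi\ (\alpha\in a_\xi\text{ and }(\xi,\operatorname{ot}(a_\xi\cap\alpha))\in x)\}.$$
Each pair in $x$ contributes at most one ordinal to $R(\vec a,x)$.

For regular uncountable $\theta$, let $\Phi(\theta)$ assert that there are a set $T\subseteq\theta$, an ordinal $\gamma<\theta$, and a sequence $\vec x=\langle x_{\eta,i}:\eta<\theta,\ i<\gamma\rangle$ of subsets of $\theta\times\theta$ with the following properties.

**(a)** $T$ is invariant, and no invariant set splits $T$.

**(b)** The following set is stationary in $\theta^+$:
$$E_T=\{\alpha<\theta^+:\operatorname{cf}\alpha<\theta\text{ and }f_\alpha(\xi)\in T\text{ for club many }\xi<\theta\}.$$

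**(c)** For every canonical function $f$ on $\theta$ and every club $C\subseteq\theta$, there is a club $D\subseteq\theta$ such that for each $\eta\in D\setminus T$ there is $i<\gamma$ for which
$$\{\xi\in C\cap\eta:(\xi,f(\xi))\in x_{\eta,i}\}$$
is unbounded in $\eta$.

**(d)** Every $\beta<\theta^+$ has a filtration $\vec a$ such that $\operatorname{ot}R(\vec a,x_{\eta,i})<\gamma$ for all $\eta<\theta$ and $i<\gamma$.

Clauses (b)–(d) say that $T$ behaves like the set $S^\theta_\gamma$ of an inner model in which $\theta=\gamma^+$. The next two lemmas together contradict the elementarity of $j$.

**Lemma 4.1.** *$M\models\Phi(\lambda)$, with witnesses $T=T_0$ and $\gamma=\kappa$.*

*Proof.* In $V$, choose for each $\eta<\lambda$ a $\subseteq$-increasing sequence $\langle x_{\eta,i}:i<\kappa\rangle$ of sets of size ${<}\kappa$ with union $\eta\times\eta$. Both $T_0$ and $\vec x$ belong to $M$. It suffices to verify (a)–(d) in $V[G]$, because $M$ has the same $H_{\lambda^+}$ as $V[G]$ and stationarity is downward absolute.

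(a) The set $T_0$ is invariant in $V$, and the same filtrations and clubs witness its invariance in $V[G]$.

Let $S=\dot S^G\subseteq\lambda$ be invariant, and let $p\in G$ force this. In $V$, define
$$F(\xi)=p\wedge\|\xi\in\dot S\|\qquad(\xi<\lambda).$$
Let $\alpha<\lambda^+$ have cofinality $\lambda$, and take $f_\alpha\in V$. By Fact 2.2, there is a club $C\in V$ such that
$$p\Vdash\forall\xi\in C\ \big(\xi\in\dot S\leftrightarrow f_\alpha(\xi)\in\dot S\big).$$
So $F(f_\alpha(\xi))=F(\xi)$ for all $\xi\in C$. Hence $F$ is invariant in $V$.

By Proposition 3.1, $F$ has a constant value $b$ on $D\cap T_0$ for some club $D$. If $b\in G$, then $D\cap T_0\subseteq S$. Otherwise $D\cap T_0\cap S=\emptyset$. So $S$ does not split $T_0$.

(b) By (C2) applied in $V$, the set $E_{T_0}$ contains $(S^{\lambda^+}_\kappa)^V$. The latter set remains stationary in $V[G]$.

(c) Given $f$ and $C$, use (C1) and Fact 2.2 to find a club $C'\subseteq C$ in $V$ on which $f$ agrees with a canonical function $f'\in V$. Let $D$ be the club of limit points of $C'$ that are closed under $f'$.

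If $\eta\in D\setminus T_0$, then $\operatorname{cf}^V\eta<\kappa$. Choose in $V$ a cofinal set $c\subseteq C'\cap\eta$ of size ${<}\kappa$. Since $\kappa$ is regular in $V$, the graph of $f'\restriction c$ is contained in some $x_{\eta,i}$. This $i$ is as required.

(d) Take any filtration $\vec a\in V$ of $\beta$. Then $R(\vec a,x_{\eta,i})$ belongs to $V$ and has size ${<}\kappa$ there. So its order type is less than $\kappa$. ∎

**Lemma 4.2.** *$V\models\neg\Phi(\kappa)$.*

*Proof.* Suppose that $T$, $\gamma$ and $\vec x$ witness $\Phi(\kappa)$ in $V$. Note that $j(\gamma)=\gamma$. Fix in $V$ a sequence $\langle f_\alpha:\alpha<\lambda\rangle$ of canonical functions on $\kappa$.

**Claim.** $\kappa\in j(T)$.

*Proof of the claim.* Suppose not, and let $y_i=j(\vec x)_{\kappa,i}$ for $i<\gamma$. For $\alpha<\lambda$ and a club $C\subseteq\kappa$ in $V$, say that $i$ *works for* $(\alpha,C)$ if
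$$\{\xi\in C:(\xi,f_\alpha(\xi))\in y_i\}$$
is unbounded in $\kappa$.

Some $i<\gamma$ works for each such pair. Indeed, let $D$ be the club given by (c) for $f_\alpha$ and $C$. Then $\kappa\in j(D)\setminus j(T)$, while $j(C)\cap\kappa=C$ and $j(f_\alpha)\restriction\kappa=f_\alpha$. So elementarity provides $i$.

Next, for each $\alpha<\lambda$ there is a single $i(\alpha)<\gamma$ that works for $(\alpha,C)$ for every club $C\in V$. Otherwise, choose in $V[G]$ a sequence $\langle C_i:i<\gamma\rangle$ of ground model clubs such that $i$ does not work for $(\alpha,C_i)$. By Fact 2.2, all the $C_i$ belong to a family in $V$ consisting of at most $\kappa$ clubs. Let $C\in V$ be a diagonal intersection of this family. Each $C\setminus C_i$ is bounded in $\kappa$. So an $i$ that works for $(\alpha,C)$ also works for $(\alpha,C_i)$, a contradiction.

Since $\lambda$ is regular in $V[G]$, there are $i<\gamma$ and $\beta<\lambda$ such that
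$$A=\{\alpha<\beta:i(\alpha)=i\}$$
has order type at least $\gamma$. Let $\vec a\in V$ be the filtration of $\beta$ given by (d).

Fix $\alpha\in A$. By (C1), there is a club $C\in V$ such that every $\xi\in C$ satisfies $\alpha\in a_\xi$ and $f_\alpha(\xi)=\operatorname{ot}(a_\xi\cap\alpha)$. Since $i$ works for $(\alpha,C)$, some $\xi\in C$ satisfies $(\xi,f_\alpha(\xi))\in y_i$. Both $\xi$ and $f_\alpha(\xi)$ are fixed by $j$, so
$$j(\alpha)\in j(\vec a)_\xi\qquad\text{and}\qquad\operatorname{ot}\big(j(\vec a)_\xi\cap j(\alpha)\big)=f_\alpha(\xi).$$
Thus $j(\alpha)\in R(j(\vec a),y_i)$.

We have shown that $j[A]\subseteq R(j(\vec a),y_i)$. By (d) and elementarity, the latter set has order type less than $j(\gamma)=\gamma$. This contradicts the choice of $A$ and proves the claim.

Now let $\alpha\in T_0$, so that $\operatorname{cf}^V\alpha=\kappa$. By the invariance of $T$, the equivalence $f_\alpha(\xi)\in T\leftrightarrow\xi\in T$ holds on a club. The claim and (C3) give
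$$\alpha=j(f_\alpha)(\kappa)\in j(T).$$
Hence $T_0\subseteq j(T)$. By (C3) and the definition of $E_T$, we also have $E_T\subseteq j(T)$, where $E_T\subseteq\lambda$ is computed in $V$.

The sets $T_0$ and $E_T$ are disjoint, and they are stationary in $V$. They remain stationary in $V[G]$, and hence in $M$. So $T_0$ splits $j(T)$ in $M$. But $T_0$ is invariant in $M$ by Lemma 4.1. This contradicts (a) and the elementarity of $j$. ∎

Since $j(\kappa)=\lambda$, Lemmas 4.1 and 4.2 contradict each other. This proves Theorem A. ∎

*Proof of the Corollary.* Part (1) follows from Theorem A and Fact 2.1.

For (2), let $\kappa=\mu^+$, and let $j:V\to M$ witness generic hugeness. By closure, $j(\kappa)=(\mu^+)^M=(\mu^+)^{V[G]}$. This is a cardinal of $V$ above $\kappa$. By the chain condition, it is at most $(\kappa^+)^V$. So $j(\kappa)=(\kappa^+)^V$, and Theorem A applies.

For (3), it suffices to treat $n=1$. Let $\kappa=\mu^+$, and let $j:V\to M$ be a witnessing embedding. The cardinal $\mu$ remains a cardinal in $M$, and hence in $V[G]$. So $\mu$ is regular, since otherwise $\operatorname{Col}(\mu,\kappa)$ would collapse it. The forcing therefore adds no sequences of ordinals of length ${<}\mu$.

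If $\mu^\nu\ge\kappa$ for some $\nu<\mu$, take an injective sequence $\vec s$ of length $\kappa$ in ${}^\nu\mu$. Since $j$ fixes every element of $({}^\nu\mu)^V$, the function $j(\vec s)_\kappa$ is a new $\nu$-sequence, which is impossible. Thus $\mu^{<\mu}=\mu$, and so $|\operatorname{Col}(\mu,\kappa)|=\kappa^{<\mu}=\kappa$. Now apply (2). ∎

## 5. Larger targets

*Proof of Theorem B.* Suppose that there is such an ideal on $[\lambda]^\kappa$, and let $j:V\to M\subseteq V[G]$ be its generic ultrapower. By closure, $\lambda=j(\kappa)$ is regular in $V[G]$, and hence in $V$. The three models have the same $\lambda^+$.

Since $\lambda$ is a limit cardinal in $V$, the formula $h_0(\xi)=(|\xi|^+)^V$ defines a function $h_0:\lambda\to\lambda$. It exceeds each canonical function of $V$ on a club. By (C1) and closure, $h_0$ belongs to $M$ and has the same property there. By elementarity, there is $h:\kappa\to\kappa$ in $V$ that exceeds each canonical function on $\kappa$ on a club.

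Let $k$ be a generic embedding given by a normal $\kappa^+$-saturated ideal on $\kappa$. By (C3), $k(h)(\kappa)>\alpha$ for every $\alpha<(\kappa^+)^V$. But $k(h)(\kappa)<k(\kappa)=(\kappa^+)^V$, a contradiction. ∎

*Proof of Theorem C.* We begin as in [3]. Let $I$ be a normal $\kappa$-dense ideal on $\kappa$, and let $j:V\to M\subseteq V[G]$ be the generic ultrapower by $J$. By closure, $\lambda$ is a successor cardinal in $V[G]$, and $K=j(I)$ is a normal $\lambda$-dense ideal on $\lambda$ there. The iteration
$$\mathbb C=\mathbb B*\mathcal P(\lambda)/\dot K$$
has a dense set of size at most $\lambda$. Below, $\lambda^+$ always means $(\lambda^+)^V$.

Let $G'$ be generic over $V[G]$ for $\mathcal P(\lambda)/K$, viewed as an ultrafilter. Let $k:V[G]\to M'$ be its ultrapower map. By Fact 2.1, $k(\lambda)=\lambda^+$ and $M'$ is closed under $\lambda$-sequences from $V[G][G']$.

In $V$, let $I'=\{X\subseteq\lambda:\ \Vdash_{\mathbb B}X\in\dot K\}$. This is a normal ideal. The map $[X]\mapsto\|X\in\dot G'\|$ embeds $\mathcal P(\lambda)/I'$ into the completion of $\mathbb C$, so $I'$ is $\lambda^+$-saturated.

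This embedding is complete. Indeed, a maximal antichain of $\mathcal P(\lambda)/I'$ has size at most $\lambda$, and its diagonal union lies in the dual filter of $I'$. By normality, $G'$ therefore contains a member of the antichain. So $U=G'\cap V$ is $V$-generic for $\mathcal P(\lambda)/I'$.

Every function $F:\lambda\to V$ in $V[G]$ agrees modulo $G'$ with a function in $V$. To see this, use the $\lambda$-c.c. to write $F(\xi)=F_0(\xi,h(\xi))$, where $F_0\in V$ and $h:\lambda\to\lambda$ is in $V[G]$. The ordinal $\alpha=k(h)(\lambda)$ is below $\lambda^+$. By (C3), $h$ agrees modulo $G'$ with a canonical function $f_\alpha\in V$.

It follows that $k\restriction V$ is the ultrapower map by $U$. By Fact 2.1,
$$W:=k(H_\lambda^V)=H_{\lambda^+}^{V[U]}.$$

The model $V[G][G']$ is an extension of $V[U]$ by a quotient poset of size at most $\lambda$. We may take its underlying set to be a subset of $\lambda$. Then the poset belongs to $W$ and its generic filter belongs to $M'$. Every bounded subset of $\lambda^+$ in $V[G][G']$ has a name in $W$ for this poset. Thus $M'$ satisfies:

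> There are a poset $Q\in W$ and a $W$-generic $g\subseteq Q$ such that every bounded subset of $k(\lambda)$ has the form $\tau^g$ with $\tau\in W$.

By elementarity, the same statement holds in $V[G]$ with $H_\lambda^V$ and $\lambda$ in place of $W$ and $k(\lambda)$. The resulting $Q$ has size ${<}\lambda$ in $V$. The filter $g$ is $V$-generic, because $\mathcal P(Q)^V\subseteq H_\lambda^V$. So $V[g]$ contains every bounded subset of $\lambda$ in $V[G]$.

Finally, by Fact 2.2, the range of any sequence of ordinals of length ${<}\lambda$ in $V[G]$ is covered by a ground model set of size ${<}\lambda$. Relative to that set, the sequence is coded by a bounded subset of $\lambda$. Hence it belongs to $V[g]$. ∎
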